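\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\AD{\mathsf{AD}}
\def\ZF{\mathsf{ZF}}
\def\DC{\mathsf{DC}}
\def\eps{\varepsilon}
\def\uh{\mathord{\upharpoonright}}
\let\term\emph

\begin{document}

\title[Martin's conjecture up to randomness]{Martin's conjecture on the hyperarithmetic and Turing degrees, up to randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume $\AD$. We show that every invariant function $f$ on the hyperarithmetic degrees, or on the Turing degrees, satisfies one of two alternatives on a cone: either $f(x)$ is above $x$, or every real below $f(x)$ is random relative to $x$ for one fixed measure. This extends Lutz's theorem on regressive functions to a dichotomy for all invariant functions. We deduce that part 1 of Martin's conjecture is equivalent for the two degree structures, that it follows from part 2, and that Turing equivalence is not Borel bounded. We also prove part 1 in full with Lebesgue measure in place of cones.
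\end{abstract}

\maketitle

\section{Introduction}

Part 1 of Martin's conjecture predicts that, under the Axiom of Determinacy, a degree invariant function is either constant on a cone or above the identity on a cone. Slaman and Steel \cite{SS} verified this for regressive functions on the Turing degrees and asked about the hyperarithmetic degrees. Their question was answered by Lutz \cite{Lutz}.

\begin{theorem}[$\ZF+\AD$; Lutz]\label{thm-lutz}
A hyp-invariant function $f\colon 2^\omega\to2^\omega$ which satisfies $f(x)\le_H x$ for all $x$ is, on a cone of hyperdegrees, either constant or equivalent to the identity.
\end{theorem}

We prove a dichotomy which needs no bound on $f$. Throughout the paper, $\le$ stands for either $\le_H$ or $\le_T$ and $\equiv$ for the associated equivalence relation. The words \term{degree}, \term{invariant} and \term{cone} refer to $\le$ unless they are qualified.

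Let $\nu$ be a Borel probability measure on $2^\omega$, possibly with atoms. A \term{$\nu$-test} is a sequence $(V_j)$ of clopen sets with $\nu(V_j)\le 2^{-j}$. A real \term{passes} the test if it lies in only finitely many $V_j$. It is \term{$\nu$-random over $x$} if it passes every $\nu$-test whose code is $\le x$. For Lebesgue measure, this is $\Delta^1_1(x)$-randomness in the hyperarithmetic case and Schnorr randomness relative to $x$ in the Turing case.

\begin{theorem}[$\ZF+\AD$]\label{thm-main}
For every invariant function $f\colon2^\omega\to2^\omega$, exactly one of the following holds.
\begin{enumerate}
\item $x\le f(x)$ for all $x$ in a cone.
\item There is a Borel probability measure $\nu$ such that, for all $x$ in a cone, every real $z\le f(x)$ is $\nu$-random over $x$.
\end{enumerate}
\end{theorem}

Constant functions fall under (2), with $\nu$ atomic. Theorem \ref{thm-lutz} follows at once: once $x$ computes $\nu$, a real which is both below $x$ and $\nu$-random over $x$ is one of the countably many atoms of $\nu$. More generally, part 1 of Martin's conjecture holds for every function which violates any one of the conclusions below.

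\begin{corollary}[$\ZF+\AD$]\label{cor-small}
Suppose $f$ is invariant and is not above the identity on any cone.
\begin{enumerate}[(a)]
\item There is a countable set which, for all $x$ in a cone, contains every real below both $x$ and $f(x)$.
\item There is one function $\omega\to\omega$ which, for all $x$ in a cone, eventually dominates every function below $f(x)$.
\item The ordinal $\omega_1^{f(x)}$ is constant on a cone.
\item $f$ is not countable-to-one on any cofinal set.
\end{enumerate}
\end{corollary}

We make three comments on these results. First, they fall short of part 1 of Martin's conjecture, because we have not been able to show that a function satisfying (2) is constant on a cone. What is left is a relativized form of a question studied by Lutz and Siskind \cite{LS}, namely whether the Lebesgue ultrafilter lies below Martin measure in the Rudin--Keisler order. (We believe that the link between this question and invariant choices of a random real was first noticed by Marks.) We can show that the remaining problem is the same for the two degree structures, and that it is a case of part 2 of the conjecture.

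\begin{corollary}[$\ZF+\AD$]\label{cor-equiv}
Part 1 of Martin's conjecture holds for the hyperarithmetic degrees if and only if it holds for the Turing degrees. If it fails, then some Turing invariant $h$ satisfies $x<_T h(x)$ and $x'\not\le_T h(x)$ on a cone. In particular, part 2 of Martin's conjecture implies part 1.
\end{corollary}

Second, no case is left over when cones are replaced by sets of full Lebesgue measure.

\begin{theorem}[$\ZF+\AD$]\label{thm-measure}
Let $f$ be invariant and let $a$ be any real. Either $f(a\oplus r)$ lies in a single degree for almost every $r$, or $a\oplus r\le f(a\oplus r)$ for almost every $r$.
\end{theorem}

Third, for Borel functions on the Turing degrees the proofs need only Borel determinacy. In Section \ref{section-borel} we use this to show that Turing equivalence is not Borel bounded in the sense of Boykin and Jackson \cite{BJ}. Thomas \cite{Thomas} had derived this from Martin's conjecture. We know of no earlier unconditional example of a countable Borel equivalence relation which is not Borel bounded.

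Besides Theorem \ref{thm-lutz}, the closest earlier results are the following. Lutz and Siskind \cite{LS} proved part 1 for order-preserving functions (see also Yu \cite{Yu}) and for measure-preserving functions, meaning those which are above each fixed real on a cone. Their work also covers the hyperarithmetic degrees. Both the measure-preserving case and the regressive case are contained in Corollary \ref{cor-small}(a). Steifer \cite{Steifer} recently proved that a countable-to-one Borel Turing invariant function has cofinal range, and hence that Turing equivalence is not universal. Together with \cite{LS}, this gives part 1 for countable-to-one Borel functions on the Turing degrees, so that case of Corollary \ref{cor-small}(d) is not new. The sources of the ideas used in our proofs are given where the ideas appear.

\section{Preliminaries}

\subsection{Background on the Two Reducibilities}

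We use only a few properties of $\le$. Call a set of natural numbers \term{$z$-enumerable} if it is c.e.\ in $z$ (in the Turing case) or $\Pi^1_1(z)$ (in the hyperarithmetic case). These sets are closed under enumeration reducibility. If the set of initial segments of $a$ is $z$-enumerable, then $a\le z$.

\begin{lemma}\label{lemma-functionals}
There are partial maps $\Psi_0,\Psi_1,\ldots$ on $2^\omega$ with the following properties. Write $\Psi_{\vec e}=\Psi_{e_k}\circ\cdots\circ\Psi_{e_1}$ for $\vec e=(e_1,\ldots,e_k)$.
\begin{enumerate}
\item $y\le z$ if and only if $y=\Psi_e(z)$ for some $e$.
\item For each $z$ there is a $z$-enumerable set $W^z$ of pairs $(\vec e,\sigma)$ such that, whenever $\Psi_{\vec e}(z)$ is defined, $(\vec e,\sigma)\in W^z$ if and only if $\sigma$ is an initial segment of $\Psi_{\vec e}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Turing case, use the Turing functionals $\Phi_e$ and enumerate $W^z$ by running their compositions. In the hyperarithmetic case, let $\Psi_{\langle i,j\rangle}(z)=\Phi_j(H^z_i)$ when $i\in\mathcal O^z$ and this computation is total. These maps have uniformly $\Pi^1_1$ graphs. Put $(\vec e,\sigma)$ in $W^z$ when $\Psi_{\vec e}(z)$ is defined and extends $\sigma$. This is $\Pi^1_1(z)$, since $\Pi^1_1$ is closed under the quantifier $\exists y\le_H z$. See \cite{Sacks} for these facts.
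\end{proof}

\subsection{Background on Determinacy and Randomness}

A set of reals is \term{cofinal} if it meets every cone. Under $\AD$, every set of reals is Lebesgue measurable and countable choice for reals holds, which suffices for the measure theory below. Martin's cone theorem says that a cofinal Turing invariant set contains a Turing cone. A countable intersection of cones contains a cone. Hence an invariant function which takes only countably many values on some cofinal set is constant (in degree) on a cone.

Part 2 of Martin's conjecture says that the Turing invariant functions above the identity are prewellordered by comparison on a cone, with the jump as successor. In particular, it says that if $h$ is Turing invariant and $h(x)>_T x$ on a cone, then $h(x)\ge_T x'$ on a cone.

We write $\nu\le x$ if some real below $x$ uniformly computes the $\nu$-measures of the clopen sets. A test \term{covers} a set if no member of the set passes it.

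\begin{lemma}\label{lemma-tests}
Let $\nu$ be a Borel probability measure on $2^\omega$.
\begin{enumerate}
\item If $(E_i)$ is a sequence of clopen sets with $\sum_i\nu(E_i)<\infty$, then $\limsup_i E_i$ is covered by a $\nu$-test computable from $(E_i)$ and a modulus of convergence for the sum. In particular, every $\nu$-null set is covered by some $\nu$-test.
\item If $\nu\le x$, $z\le x$ and $z$ is $\nu$-random over $x$, then $z$ is an atom of $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $i_0<i_1<\cdots$ with $\sum_{i\ge i_j}\nu(E_i)\le2^{-j}$ and let $V_j=\bigcup_{i_j\le i<i_{j+1}}E_i$. For (2), if $\nu(\{z\})=0$ then we can search for a cylinder $V_j$ around $z$ with $\nu(V_j)<2^{-j}$. This gives a test below $x$ which $z$ does not pass.
\end{proof}

\subsection{Rotation Lemmas}

Let $G=SO(3)$, with Haar probability measure $\mu$ and the bi-invariant metric $d$ given by the operator norm. Rotations with rational entries are dense in $G$. For $i=1,2,3$, let $u_i(t)$ be the rotation by angle $t$ about the $i^\text{th}$ coordinate axis. Then $d(u_i(t),u_i(t'))\le|t-t'|$.

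If $(\alpha,\beta,\gamma)$ is uniform in $[0,1]^3$, then $u_3(2\pi\alpha)\,u_1(\arccos(2\beta-1))\,u_3(2\pi\gamma)$ has distribution $\mu$. Off a null set, this parametrization by Euler angles is injective with computable inverse. Interleaving the binary expansions of $\alpha,\beta,\gamma$ therefore gives an isomorphism $g\mapsto\hat g$ from $(G,\mu)$ to $2^\omega$ with Lebesgue measure. For almost every $g$, an oracle computes $g$ if and only if it computes $\hat g$.

We need one deep fact.

\begin{theorem}[Lubotzky, Phillips and Sarnak \cite{LPS}]
The operator which averages over the six rotations $u_i(\pm\arccos(-3/5))$ has norm at most $\sqrt5/3$ on the functions of mean zero in $L^2(S^2)$.
\end{theorem}

Every irreducible representation of $G$ occurs in $L^2(S^2)$, so the same bound holds for left translation on $L^2(G)$. Let $S$ be the list of all $6^{16}$ products of sixteen of these rotations. Its entries are rational matrices, and $(\sqrt5/3)^{16}<1/100$. For $h\in G$, define
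\[
P_h\phi(g)=\frac1{|S|}\sum_{s\in S}\phi(sgh).
\]
Let $\Pi$ be the orthogonal projection onto the constants. Right translation is unitary and fixes the constants, so
\begin{equation}\label{eq-gap}
\|P_h-\Pi\|\le 1/100\qquad\text{for every }h\in G.
\end{equation}

The next lemma is a measurable version of the pruning argument used by Upfal \cite{Upfal} for expander networks with faulty nodes.

\begin{lemma}\label{lemma-core}
Let $h\in G$ and $\eps\le1/1000$, and suppose $\mu(K)\ge1-\eps$. There is a set $C\subseteq K$ with $\mu(C)\ge1-2\eps$ such that, for every $g\in C$, at least $9/10$ of the entries $s$ of $S$ satisfy $sgh\in C$.
\end{lemma}

\begin{proof}
Let $B_0=G\setminus K$ and $B_{k+1}=B_0\cup\{g\mid P_h1_{B_k}(g)>1/10\}$. These sets increase. If $\mu(B_k)\le2\eps$, then Chebyshev's inequality and \eqref{eq-gap} give
\[
\mu(B_{k+1})\le\eps+100\,\|P_h1_{B_k}\|_2^2\le\eps+100\left(4\eps^2+2\eps\cdot10^{-4}\right)\le2\eps.
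\]
Let $C=G\setminus\bigcup_kB_k$. If more than a tenth of the points $sgh$ lie outside $C$, then, as $S$ is finite, they all lie in a single $B_k$. Hence $g\in B_{k+1}$.
\end{proof}

A \term{word} is a finite sequence of entries of $S$. A \term{$c$-bushy tree of height $n$} is a nonempty set of words of length at most $n$, closed under initial segments, in which every word of length less than $n$ has at least $c|S|$ one-letter extensions. The intersection of two $9/10$-bushy trees of height $n$ is $4/5$-bushy. The next lemma comes from the standard estimate for the probability that a walk on an expander stays in a given set.

\begin{lemma}\label{lemma-steer}
For every $\rho>0$ there is a $J$ with the following property. Let $g,h\in G$ and $\mu(D)\ge1/4$. Then every $4/5$-bushy tree of height $J$ contains a word $(s_1,\ldots,s_k)$ such that $d(s_k\cdots s_1gh^k,g')\le\rho$ for some $g'\in D$.
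\end{lemma}

\begin{proof}
Let $M$ be multiplication by the indicator of $G\setminus D$. Since $\|M\Pi M\|\le3/4$, we have $\|MP_hM\|\le0.76$.

Suppose a $4/5$-bushy tree of height $J\ge1$ contains no word as in the statement. By bi-invariance of $d$, we then have $s_k\cdots s_1ph^k\notin D$ for every word in the tree and every $p$ in the ball $B$ of radius $\rho$ around $g$. So $(MP_hM)^J1\ge0.8^J$ on $B$. Taking $L^2$ norms gives $0.8^J\mu(B)^{1/2}\le0.76^J$. As $\mu(B)$ is positive and depends only on $\rho$, this fails for a large enough $J$ depending only on $\rho$.
\end{proof}

Finally, a finite table is enough to predict a measurable function on most of $G$.

\begin{lemma}\label{lemma-guess}
Let $\phi$ be a measurable function from a conull subset of $G$ to $\omega$, and let $\eps>0$. There are a compact set $K\subseteq\operatorname{dom}\phi$ with $\mu(K)>1-\eps$, a number $\eta>0$ and an algorithm such that:
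\begin{enumerate}
\item $\phi(g)=\phi(g')$ whenever $g,g'\in K$ and $d(g,g')\le\eta$;
\item given a program for a computable point $p\in G$, the algorithm halts, and its output equals $\phi(g)$ for every $g\in K$ with $d(g,p)\le\eta$.
\end{enumerate}
\end{lemma}

We call this output the \term{guess} for $\phi$ at $p$.

\begin{proof}
By Lusin's theorem, choose $K$ so that $\phi$ is continuous on it. Then choose a rational $\eta>0$ so that points of $K$ within $4\eta$ of each other have the same value. Fix a finite $\eta/2$-dense set $Q$ of rational rotations. To each $q\in Q$, assign the common value of $\phi$ on the points of $K$ within $2\eta$ of $q$, or a default value if there are none. The algorithm finds some $q\in Q$ with $d(q,p)<\eta$ and outputs the value assigned to it.
\end{proof}

\section{Proof of the Main Theorem}

Lutz proves Theorem \ref{thm-lutz} by replacing $f$ with a function that is continuous on a pointed perfect tree. That step depends on $f$ being regressive. We study $f$ on random extensions $a\oplus r$ instead, where Lusin's theorem gives continuity outside a set of small measure. Say that $f$ is \term{trivial over $a$} if $f(a\oplus r)$ lies in a single degree for almost every $r$. The proof has three steps.
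\begin{itemize}
\item If $f$ is not trivial over $a$, we code $a$ as an angle of rotation and show that $f(a\oplus r)$ can recover the angle. The lemmas above let us work around the small set on which we have no control.
\item Fubini's theorem then gives Theorem \ref{thm-measure}. So a function which is not above the identity is trivial over every real in a cone.
\item For such a function we define a game. Triviality prevents the first player from winning, and a winning strategy for the second player yields the measure $\nu$.
\end{itemize}
We work in $\ZF+\AD$ in this section and the next.

\subsection{Recovering an angle}

The idea of iterating finitely many reductions to extract a real is familiar from the uniform case of Martin's conjecture; see Bard \cite{Bard}. Recovering a real parameter from an accumulated displacement is also the mechanism in the proof of the rigidity of the Turing degrees \cite{OpenAI}, where category and preservation of joins keep the reductions fixed. In our setting the reductions fail on a set which we cannot recognize, so the decoding must tolerate errors.

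\begin{lemma}\label{lemma-coding}
Let $a\in2^\omega$ and $\theta=\sum_n2a(n)3^{-n-1}$. Let $F\colon G\to2^\omega$ be a measurable function all of whose fibers are null. Suppose that for almost every $g$,
\[
F(s\,g\,u_i(\theta))\le F(g)\qquad\text{for all }s\in S\text{ and }i\in\{1,2,3\}.
\]
Then $a\le F(g)$ for almost every $g$.
\end{lemma}

\begin{proof}
Fix $0<\eps\le1/2000$. We will show that $a\le F(g)$ on a set of measure at least $1-4\eps$.

\medskip\noindent\textbf{Choosing an axis.}
Let $\delta(h)=\mu\{g\mid F(gh)\ne F(g)\}$. Invariance of $\mu$ gives $\delta(hh')\le\delta(h)+\delta(h')$ and $\delta(h^{-1})=\delta(h)$. Since the fibers of $F$ are null, Fubini's theorem gives $\delta(h)=1$ for almost every $h$. The map $(t_1,t_2,t_3)\mapsto u_1(t_1)u_2(t_2)u_3(t_3)$ is a local diffeomorphism at the origin. It follows that there is an $i$ such that $\delta(u_i(t))\ge1/3$ for arbitrarily small $t>0$. Write $u=u_i$.

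\medskip\noindent\textbf{Choosing the parameters.}
We make the following choices, in order.
\begin{enumerate}
\item For almost every $g$ and each $s\in S$, let $e_s(g)$ be the least $e$ with $\Psi_e(F(g))=F(sgu(\theta))$. Apply Lemma \ref{lemma-guess} to $g\mapsto(e_s(g))_{s\in S}$ to get $K_1$ and $\eta_1$.
\item Choose $0<t<\eta_1/2$ with $\delta(u(t))\ge1/3$. Choose $m$ so large that the \term{label} $\ell(g)=F(g)\uh m$ satisfies $\mu\{g\mid\ell(gu(t))\ne\ell(g)\}>3/10$. The same inequality then holds for $-t$.
\item Apply Lemma \ref{lemma-guess} to $\ell$ to get $K_2$ and $\eta_2$. Each of the two sets
\[
D_\pm=\{g\in K_2\mid gu(\pm t)\in K_2\text{ and }\ell(gu(\pm t))\ne\ell(g)\}
\]
has measure at least $3/10-2\eps>1/4$.
\item Choose a rational $\rho>0$ with $4\rho\le\eta_1$ and $3\rho\le\eta_2$. Let $J$ be given by Lemma \ref{lemma-steer}.
\item Apply Lemma \ref{lemma-core} to $K_1\cap K_2$ and $h=u(\theta)$ to get $C$, with $\mu(C)\ge1-4\eps$.
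\end{enumerate}
Fix $g\in C$ and let $z=F(g)$. We will show that $a\le z$. Choose a rational rotation $q$ with $d(q,g)\le\rho$. Also choose a rational interval $I=[b,b']$ which contains $\theta$ and has length at most $\rho/(J+1)$.

\medskip\noindent\textbf{Testing a candidate.}
For a word $w=(s_1,\ldots,s_k)$ and a rational $\tau\in I$, define the true position and the predicted position by
\[
g_w=s_k\cdots s_1\,g\,u(k\theta),\qquad q^\tau_w=s_k\cdots s_1\,q\,u(k\tau).
\]
The point $q_w^\tau$ is computable uniformly in $w$ and $\tau$, and
\begin{equation}\label{eq-drift}
d\big(q^\tau_w,\ g_w\,u(k(\tau-\theta))\big)=d(q,g)\le\rho.
\end{equation}
Let $\vec e(w,\tau)$ be the sequence of length $k$ whose $j^\text{th}$ entry is the guess for $e_{s_j}$ at $q^\tau_{w\uh(j-1)}$. Let $\ell(w,\tau)$ be the guess for $\ell$ at $q_w^\tau$. Both are computable functions of $w$ and $\tau$.

Call $w$ a \term{$\tau$-conflict} if $(\vec e(w,\tau),\sigma)\in W^z$ for some string $\sigma$ of length $m$ other than $\ell(w,\tau)$. Say that $\tau$ is \term{rejected at level $n$} if every $9/10$-bushy tree of height $n$ contains a $\tau$-conflict. For each $n$ there are only finitely many such trees. So the set of pairs $(\tau,n)$ with $\tau$ rejected at level $n$ is enumeration reducible to $W^z$, and is therefore $z$-enumerable.

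Let $T_n$ be the set of words $w$ of length at most $n$ such that $g_v\in C$ for every initial segment $v$ of $w$. By the choice of $C$, this is a $9/10$-bushy tree of height $n$. It is used only in the verification.

Suppose that $w\in T_n$ and $|w|\cdot|\tau-\theta|\le t+\rho$. By \eqref{eq-drift}, every initial segment $v$ of $w$ satisfies $d(q^\tau_v,g_v)\le t+2\rho\le\eta_1$. Thus all the indices in $\vec e(w,\tau)$ are guessed correctly, and $\Psi_{\vec e(w,\tau)}(z)=F(g_w)$. For such $w$ we conclude that
\begin{equation}\label{eq-conflict}
w\text{ is a $\tau$-conflict}\iff\ell(g_w)\ne\ell(w,\tau).
\end{equation}

\medskip\noindent\textbf{Close candidates are not rejected.}
Suppose $n|\tau-\theta|\le\rho$. For $w\in T_n$, \eqref{eq-drift} gives $d(q^\tau_w,g_w)\le2\rho\le\eta_2$, so $\ell(w,\tau)=\ell(g_w)$. By \eqref{eq-conflict}, $T_n$ contains no $\tau$-conflict. Hence $\tau$ is not rejected at level $n$.

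\medskip\noindent\textbf{Distant candidates are rejected.}
Let $\Delta=|\tau-\theta|$ and suppose $n\Delta\ge t+\rho$. Let $\pm$ denote the sign of $\tau-\theta$, and let $k$ be least with $k\Delta\ge t$. Since $(J+1)\Delta\le\rho$, we have
\begin{equation}\label{eq-window}
t\le j\Delta\le t+\rho\qquad\text{for }k\le j\le k+J.
\end{equation}
In particular $k+J\le n$.

Let $R$ be any $9/10$-bushy tree of height $n$. Then $R\cap T_n$ is $4/5$-bushy, so it contains a word $v$ of length $k$. Apply Lemma \ref{lemma-steer} to the part of $R\cap T_n$ above $v$, with starting point $g_v$ and $h=u(\theta)$. We get a word $w\in R\cap T_n$ with $k\le|w|\le k+J$ and a point $g'\in D_\pm$ with $d(g_w,g')\le\rho$. Both points are in $K_2$, so $\ell(g_w)=\ell(g')$. On the other hand, \eqref{eq-drift} and \eqref{eq-window} give
\[
d\big(q^\tau_w,\ g'u(\pm t)\big)\le3\rho\le\eta_2.
\]
As $g'u(\pm t)\in K_2$, it follows that $\ell(w,\tau)=\ell(g'u(\pm t))\ne\ell(g')$. By \eqref{eq-conflict}, $w$ is a $\tau$-conflict in $R$. Hence $\tau$ is rejected at level $n$.

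\medskip\noindent\textbf{Decoding.}
Let $p$ be rational. We claim that $p<\theta$ if and only if, for some $n\ge1$, every $\tau\in I$ of the form $b+j\rho/n$ with $j\in\omega$ and $\tau\le p$ is rejected at level $n$. If $p<\theta$, any $n$ with $n(\theta-p)\ge t+\rho$ works. If $p\ge\theta$, then for each $n$ the largest such $\tau$ with $\tau\le\theta$ is within $\rho/n$ of $\theta$, so it is not rejected at level $n$.

Thus the set of rationals below $\theta$ is $z$-enumerable. The same argument with the points $b'-j\rho/n$ applies to the rationals above $\theta$. So the set of initial segments of $a$ is $z$-enumerable, and $a\le z$.
\end{proof}

\subsection{Proving the dichotomy for Lebesgue measure}

\begin{proof}[Proof of Theorem \ref{thm-measure}]
We first show that for every real $b$,
\begin{equation}\label{eq-half}
\text{either $f$ is trivial over $b$, or $b\le f(b\oplus r)$ for almost every $r$.}
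\end{equation}
The degree of $f(b\oplus r)$ is unaffected by finite changes to $r$. So if $r\mapsto f(b\oplus r)$ has a fiber of positive measure, then $f$ is trivial over $b$ by the zero-one law. Otherwise, let $F(g)=f(b\oplus\hat g)$ and let $\theta$ be the angle which codes $b$. For almost every $g$, each point $g'=sgu_i(\theta)$ satisfies $b\oplus\widehat{g'}\equiv_T b\oplus\hat g$, and so $F(g')\equiv F(g)$. Now Lemma \ref{lemma-coding} gives \eqref{eq-half}.

Let $Z$ be the set of $r_0$ such that $f$ is trivial over $a\oplus r_0$. By the zero-one law, $Z$ is null or conull. If it is conull, then for almost every $(r_0,r_1,r_2,r_3)$,
\[
f(a\oplus r_0\oplus r_1)\equiv f(a\oplus r_0\oplus r_3)\equiv f(a\oplus r_2\oplus r_3).
\]
Here we used triviality over $a\oplus r_0$ and then over $a\oplus r_3$. So $f$ is trivial over $a$.

If $Z$ is null, then \eqref{eq-half} gives $a\oplus r_0\le f(a\oplus r_0\oplus r_1)$ for almost every pair $(r_0,r_1)$. Exchanging $r_0$ and $r_1$ does not change the degree of the right side, so also $r_1\le f(a\oplus r_0\oplus r_1)$ for almost every pair. This is the second alternative of the theorem.
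\end{proof}

\subsection{Extracting a measure from a game}

The next lemma was suggested by the theorem of Farah and Zapletal \cite{FZ} that, among definable ccc ideals, only measure ideals have the Fubini property with the null ideal. We give a direct proof. It combines Martin's game for the cone theorem with Kelley's method of producing measures \cite{Kelley} and Bartoszy\'nski's device of splitting a null set into alternating blocks \cite{Bart}.

\begin{lemma}\label{lemma-game}
Suppose $f$ is invariant and is trivial over every real in some Turing cone. Then there are a Borel probability measure $\nu$ and a real $c$ such that, for all $x\ge_T c$, every $z\le f(x)$ passes every $\nu$-test computable from $x$.
\end{lemma}

\begin{proof}
A \term{$k$-spread} is a nonempty finite list of clopen sets, with repetitions allowed, such that each real belongs to at most a $2^{-k}$ fraction of the entries. Consider the following game. In round $k$, player I plays a bit $x(k)$ and a $k$-spread. Player II then plays a bit $y(k)$ and chooses an entry $U_k$ of the spread. Player I wins if
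\[
y\le_T x\quad\text{and}\quad\text{some }z\le f(x)\text{ belongs to infinitely many }U_k.
\]
The moves can be coded by integers, so the game is determined.

\medskip\noindent\textbf{Player I has no winning strategy.}
Suppose otherwise. Let $a$ be a real which computes a winning strategy and over which $f$ is trivial. Given $r\in2^\omega$, let II respond as follows. The real $y$ is $a\oplus r$. When offered a spread with $M$ entries, II reads the next $l$ bits of $r$ not yet used for a choice, where $l\ge1$ is least with $2^l\ge M$. These bits, taken as a number modulo $M$, select the entry.

At least $k$ bits of $r$ are used for choices before round $k$. So the $k^\text{th}$ move of I depends only on bits which have already been used. Conditional on those bits, each entry is chosen with probability at most $2/M$. Hence each fixed real $z$ belongs to $U_k$ with probability at most $2^{1-k}$. By the Borel--Cantelli lemma, $z$ almost surely belongs to only finitely many $U_k$.

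Let $x_r$ be the real played by I. The run is computable from $a\oplus r$ and I wins it, so $x_r\equiv_T a\oplus r$. By triviality, $\{z\mid z\le f(x_r)\}$ is the same countable set for almost every $r$. Almost surely, none of its members lies in infinitely many $U_k$. So I loses almost every run, a contradiction.

\medskip\noindent\textbf{Defining the measure.}
Fix a winning strategy for II, coded by a real $c$. A \term{situation} in round $k$ consists of the first $k$ moves of I together with a value for $x(k)$. A clopen set $U$ is \term{available} in this situation if there is a $k$-spread which I can play there and from which the strategy chooses $U$.

We claim that for each situation in round $k$, some probability measure gives every unavailable clopen set mass at least $2^{-k}$. No $k$-spread consists entirely of unavailable sets, since the strategy must choose one of its entries. So if $E_1,\ldots,E_N$ are unavailable, then
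\[
\max_{z\in2^\omega}\sum_j p_j1_{E_j}(z)\ge2^{-k}
\]
for every rational probability vector $(p_j)$, and by continuity for every probability vector. Apply von Neumann's minimax theorem on the finitely many atoms of the algebra generated by the $E_j$. It gives a probability measure under which each $E_j$ has mass at least $2^{-k}$. The claim follows by compactness of the space of probability measures on $2^\omega$.

Enumerate the situations computably as $\pi_0,\pi_1,\ldots$. Choose such a measure $\nu_n$ for each $\pi_n$, and let $\nu=\sum_n2^{-n-1}\nu_n$. If $\pi_n$ is a situation in round $k$, put $N(\pi_n)=n+k+2$. Then for every situation $\pi$,
\begin{equation}\label{eq-available}
\text{every clopen $U$ with }\nu(U)\le2^{-N(\pi)}\text{ is available in }\pi.
\end{equation}
A spread which witnesses this can be found by a search computable from $c$.

\medskip\noindent\textbf{Passing a test.}
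Let $x\ge_T c$ and let $(V_j)$ be a $\nu$-test computable from $x$. We build two runs against the strategy, in both of which I plays the real $x$. At step $n$ we play one more round of the first run if $n$ is even, and of the second run if $n$ is odd.

Let $N_n$ be the value of $N$ at the situation in which step $n$ takes place. It depends only on $x$ and on the earlier steps of the same parity. In particular, $N_{n+1}$ is known before step $n$ is carried out. Set $j_0=N_0$ and $j_{n+1}=\max(j_n+1,N_{n+1})$. At step $n$, player I plays a spread which makes the strategy choose
\[
\bigcup_{j_n<j\le j_{n+1}}V_j.
\]
This is possible by \eqref{eq-available}, because this set has measure at most $2^{-j_n}\le2^{-N_n}$.

Both runs are computable from $x$, so $y\le_T x$ holds in each. Since II wins both, each $z\le f(x)$ lies in only finitely many of the sets chosen in either run. The blocks used in the two runs together include every $j>j_0$. Hence $z$ passes the test.
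\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The set $\{x\mid x\le f(x)\}$ is invariant. If it contains a Turing cone, then it contains a cone and (1) holds. Otherwise it is disjoint from some Turing cone. By Theorem \ref{thm-measure}, $f$ is trivial over every real in that Turing cone. Take $\nu$ and $c$ from Lemma \ref{lemma-game}.

Suppose $c\le x$, and let $v\le x$ code a $\nu$-test. The real $x^*=x\oplus c\oplus v$ computes both $c$ and the test. Also $x^*\equiv x$, so $f(x^*)\equiv f(x)$. By Lemma \ref{lemma-game} applied to $x^*$, every $z\le f(x)$ passes the test. This proves (2).

If (1) and (2) both held, then by Lemma \ref{lemma-tests}(2) every real in some cone would be an atom of $\nu$. This is impossible, since there are only countably many atoms.
\end{proof}

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor-small}]
Let $\nu$ be as in Theorem \ref{thm-main}(2). For (a), take the set of atoms of $\nu$ and use Lemma \ref{lemma-tests}(2). For (b) and (c), note the following consequence of Lemma \ref{lemma-tests}(1): given any $\nu$-null set, there is a cone of $x$ on which no $z\le f(x)$ belongs to that set.

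For (b), identify functions $\phi\colon\omega\to\omega$ with reals coding their graphs. Choose $B(n)$ so that $\nu\{\phi\mid\phi(n)>B(n)\}\le2^{-n}$. The functions which are not eventually dominated by $B$ form a null set.

For (c), the set of codes for well-orders is $\nu$-measurable, so it has a Borel subset of the same measure. By $\mathbf\Sigma^1_1$-bounding, there is an $\alpha<\omega_1$ such that the codes for well-orders of length at least $\alpha$ form a null set. So $\omega_1^{f(x)}\le\alpha$ on a cone. An invariant ordinal with only countably many possible values is constant on a smaller cone.

For (d), suppose $f$ is countable-to-one on a cofinal set $A$. Every real in some Turing cone is Turing equivalent to a member of $A$. If $a$ is in this Turing cone, then each degree contains $f(a\oplus r)$ for only countably many $r$, so $f$ is not trivial over $a$. By Theorem \ref{thm-measure}, the invariant set $\{x\mid x\le f(x)\}$ is cofinal. It therefore contains a cone, contrary to the hypothesis.
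\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-equiv}]
Recall that $x\le_T\mathcal O^x$, and that $x\equiv_H y$ implies $\mathcal O^x\equiv_T\mathcal O^y$.

Assume part 1 for the Turing degrees and let $f$ be hyp-invariant. The function $x\mapsto\mathcal O^{f(x)}$ is Turing invariant. If it is constant on a Turing cone, then $f$ takes countably many values there, so $f$ is constant on a cone. If it is above the identity on a Turing cone, then $f$ is countable-to-one there, so $f$ is above the identity on a cone by Corollary \ref{cor-small}(d).

Now assume part 1 for the hyperarithmetic degrees and let $f$ be Turing invariant. The function $x\mapsto f(\mathcal O^x)$ is hyp-invariant. So it is constant or above the identity on the cone of hyperdegrees above some $b$. Accordingly, on the cofinal set $\{\mathcal O^x\mid x\ge_H b\}$, the function $f$ takes countably many values or is countable-to-one. We conclude as before.

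Finally, suppose $f$ is a counterexample to part 1 for the Turing degrees. Let $\nu$ be as in Theorem \ref{thm-main}(2), and define the Turing invariant function
\[
h(x)=x\oplus f(x').
\]
Since $f$ is not constant on a cone, there is a cone on which its values are not atoms of $\nu$. So for all $x$ in some cone, $\nu\le_T x$ and $f(x')$ is a non-atom which is $\nu$-random over $x'$. Fix such an $x$. By Lemma \ref{lemma-tests}(2), $x<_T h(x)$.

For each $e$, the set $X_e=\{z\mid\Phi_e(x\oplus z)=x'\}$ is $\nu$-null, by the majority vote argument of Sacks. Indeed, otherwise it would have relative measure greater than $1/2$ in some cylinder, and a vote over that cylinder would compute $x'$ from $x$. Now $X_e$ is the decreasing intersection of the sets
\[
O_n=\{z\mid\Phi_e(x\oplus z)\text{ extends }x'\uh n\}.
\]
Each $O_n$ is $\Sigma^0_1(x)$, and both its index and its measure are computable from $x'$, uniformly in $n$. Using $x'$, pass to a subsequence whose $i^\text{th}$ term has measure less than $2^{-i}$, and split each term into disjoint clopen pieces. The sum of the measures of all the pieces is finite and computable from $x'$. So by Lemma \ref{lemma-tests}(1), $X_e$ is covered by a test computable from $x'$. Hence $f(x')\notin X_e$ for every $e$, which means that $x'\not\le_T h(x)$.
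\end{proof}

\section{The Case of Borel Functions}\label{section-borel}

Borel functions on the hyperarithmetic degrees are regressive on a cone, and Lutz \cite{Lutz} has already treated them without $\AD$. So in this section $\le$ is Turing reducibility.

\begin{theorem}[$\ZF+\DC$]\label{thm-borel}
Theorems \ref{thm-main} and \ref{thm-measure} and parts (a) and (b) of Corollary \ref{cor-small} hold for every Borel Turing invariant function.
\end{theorem}

\begin{proof}
Apart from countable choice, we used $\AD$ for measurability, for the cone theorem and for the game in Lemma \ref{lemma-game}. When $f$ is Borel, all the sets and functions whose measurability we needed are Borel. In particular, the set $Z$ in the proof of Theorem \ref{thm-measure} is Borel: it consists of those $r_0$ such that $f(a\oplus r_0\oplus r_1)\equiv_T f(a\oplus r_0\oplus r_2)$ for almost every $(r_1,r_2)$. The cone theorem was applied to the Borel set $\{x\mid x\le_T f(x)\}$. The winning condition of the game is arithmetic in the run and $f(x)$, so it too is Borel. Thus Borel determinacy suffices.
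\end{proof}

A countable Borel equivalence relation $E$ on $X$ is \term{Borel bounded} \cite{BJ} if for every Borel $\phi\colon X\to\omega^\omega$ there is a Borel $\psi\colon X\to\omega^\omega$ with two properties: $\psi(x)$ eventually dominates $\phi(x)$ for every $x$, and $\psi(x)$ and $\psi(y)$ eventually agree whenever $x\mathrel Ey$.

\begin{theorem}[$\ZF+\DC$]
Turing equivalence is not Borel bounded.
\end{theorem}

\begin{proof}
Let $\phi(x)$ be the function whose graph is coded by $x$, or the zero function if there is none. Suppose $\psi$ is as in the definition. Identifying functions with their graphs, we may regard $\psi$ as a Borel Turing invariant function.

Given any $B\in\omega^\omega$, every cone contains the graph of a function which is everywhere larger than $B$, since we can code the base of the cone into the parities of its values. So $\psi$ violates Corollary \ref{cor-small}(b). By Theorem \ref{thm-borel}, there is an $a$ such that $x\le_T\psi(x)$ for all $x\ge_T a$.

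For $N\in\omega$, let $F_N(g)$ be the restriction of $\psi(a\oplus\hat g)$ to $[N,\infty)$. Since $F_N(g)$ computes $\hat g$, the fibers of $F_N$ are null. Since $S$ is finite, we can choose $N$ so that, outside a set of measure $1/10$, we have $F_N(sg)=F_N(g)$ for all $s\in S$. The distribution of $F_N$ has no atoms, so some measurable union $A$ of its fibers has measure $1/2$. Taking $h$ to be the identity in \eqref{eq-gap}, we get
\[
\frac12-\frac1{10}\le\langle P_h1_A,1_A\rangle\le\frac14+\frac1{100},
\]
which is a contradiction.
\end{proof}

\end{document}
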